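\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{theorema}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\fin}{end}
\DeclareMathOperator{\beg}{beg}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\area}{area}

\begin{document}
\title[Dimension of non-uniformly hyperbolic horseshoes]{Hausdorff dimension of non-uniformly hyperbolic horseshoes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C45, 37D25, 37E30, 37G25}

\begin{abstract}
We compute the Hausdorff dimension of the non-uniformly hyperbolic horseshoes which, by the work of Palis and Yoccoz, appear for most parameters after a heteroclinic bifurcation of a slightly thick horseshoe on a surface. It is the sum of the transverse dimensions of the stable and unstable laminations, as conjectured by Matheus, Palis and Yoccoz.
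\end{abstract}

\maketitle

\section{Introduction}
The dimension of an invariant set of saddle type is expected to be the sum of two contributions, one from the expanding direction and one from the contracting direction. For uniformly hyperbolic horseshoes of smooth surface diffeomorphisms this is classical \cite{MM,PV}. The proof rests on the local product structure, which breaks down when stable and unstable manifolds become tangent inside the set.

This paper establishes the sum formula for the non-uniformly hyperbolic horseshoes of Palis and Yoccoz \cite{PY}. These sets are created by a heteroclinic bifurcation, and their orbits may return to the region of tangency infinitely often and arbitrarily deeply.

Let $g_0$ be a $C^\infty$ diffeomorphism of a compact surface with a horseshoe $K$. Let $O_s,O_u\in K$ be periodic points in distinct orbits such that $W^s(O_s)$ and $W^u(O_u)$ have a quadratic tangency at a point $\zeta_0\notin K$. Assume that the union of $K$ and the orbit of $\zeta_0$ is the maximal invariant set of a small neighborhood $U$ of it. Let $(g_t)$ be a smooth family which unfolds the tangency with nonzero speed, creating two transverse intersections for $t>0$. The object of study is
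$$\Lambda_t=\bigcap_{n\in\mathbb Z}g_t^{-n}(U).$$

Let $d_s^0,d_u^0\in(0,1)$ be the transverse dimensions of $W^s(K)$ and $W^u(K)$. If $d_s^0+d_u^0<1$, then $\Lambda_t$ is uniformly hyperbolic for most small $t$ \cite{PT}, and the classical formula applies. We assume instead that $K$ is \emph{slightly thick}:
\begin{equation}\label{H}
d_s^0+d_u^0>1,\qquad (d_s^0+d_u^0)^2+\max\{d_s^0,d_u^0\}^2<d_s^0+d_u^0+\max\{d_s^0,d_u^0\}.
\end{equation}
Under this condition, and given constants $0<\varepsilon_0\ll\eta\ll\tau\ll1$, Palis and Yoccoz select a set of \emph{strongly regular} parameters in $[\varepsilon_0,2\varepsilon_0]$ whose relative measure tends to $1$ as $\varepsilon_0\to0$. For each such $t$ they construct laminations by stable and by unstable curves, of transverse Hausdorff dimensions $d_s=d_s(t)$ and $d_u=d_u(t)$. Not every orbit in $\Lambda_t$ meets these laminations.

\begin{theorema}
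Assume \eqref{H}, and let $\varepsilon_0\ll\eta\ll\tau$ be sufficiently small. For every strongly regular parameter $t\in[\varepsilon_0,2\varepsilon_0]$,
$$\dim_H\Lambda_t=d_s+d_u.$$
In particular, this formula holds on a set of parameters $t>0$ of density one at $t=0$.
\end{theorema}

The formula was conjectured by Matheus, Palis and Yoccoz \cite[Sect.1.2]{MPY}. It is shown in \cite{PY} that $\Lambda_t$ meets each unstable curve in a set of dimension $d_s$, and that its stable set has zero area. Matheus and Palis \cite{MP} proved that the stable set has dimension less than $2$. In \cite{MPY} the dimension of the stable set was found to be $1+d_s$, in a region occupying about three percent of \eqref{H} and under a condition on eigenvalues. This gives $\dim_H\Lambda_t\le1+\min\{d_s,d_u\}$ there, which is the best earlier bound we know of. As explained in \cite[Sect.1.3]{MPY}, covers of the stable and unstable sets cannot simply be intersected, because they need not be transverse.

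Our starting point is Takahasi's treatment of H\'enon-like maps at the first bifurcation \cite{T}. He sorts the points of the unstable manifold by their rate of recurrence to a critical set, defined in the spirit of \cite{BC}. Slowly recurrent points are handled by hyperbolic estimates. For the other points the time scales of successive deep returns grow geometrically, which forces their dimension to be small. A dimension formula then holds as soon as its value exceeds the dimension of this bad set.

We use the same dichotomy, but three new difficulties arise.
\begin{itemize}
\item[(i)] The bad set must be estimated in the plane, where its covers are folded many times. We bound the higher derivatives of the iterates of \cite{PY}, and control the folding by polynomial approximation, following Yomdin \cite{Y,YC}. The idea of estimating these covers through their area is from \cite{MPY}.
\item[(ii)] Outside the bad set we must find a time at which past and future are transverse. This extends the analysis along one unstable curve in \cite[Sect.11]{PY}.
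\item[(iii)] The strips describing the past and the future do not exist at all scales. As for infinite iterated function systems \cite{MU}, box and Hausdorff dimensions might differ, so the usual product inequality is not enough. We choose the scale point by point.
\end{itemize}

Sect.2 recalls what we need from \cite{PY} and develops the tools. Sect.3 contains the proof of the theorem.

\section{Preliminaries}
The results quoted from \cite{PY} are labeled (A1)--(A7); see also the summaries in \cite{MP,MPY}. Every statement below has a time-reversed version, which we use freely.

Let $\beta>1$ be the constant in (A7), which depends only on $g_0$. Put
$$\sigma=d_s^0+d_u^0-1,\qquad \mu=1-1/\beta,\qquad c=\mu\sigma/4\in(0,1/4).$$
We then choose $\kappa$ small, $m$ large, $\varepsilon$ small, $r$ large, and finally $\tau,\eta,\varepsilon_0$ small, in this order. Constants denoted by $C$, and those implicit in $O(\cdot)$ and $\asymp$, do not depend on $\varepsilon_0$. We fix a strongly regular $t$ and write $g=g_t$, $\Lambda=\Lambda_t$ and $z_n=g^nz$. When two points are compared, $\Delta x$ is the difference of their coordinates $x$.

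\subsection{Affine-like maps}\label{affine}
The continuation of $K$ has a Markov partition by disjoint rectangles with coordinates $(x,y)$, in which $x$ is expanded. Let $R$ be their union. An orbit in $\Lambda$ can leave $R$ only through a tongue $L_u$ of diameter $O(\varepsilon_0^{1/2})$. It then spends $N_0-1$ iterates outside $R$ and comes back in $L_s=G(L_u)$, where $G=(G_1,G_2)=g^{N_0}$. The set $\Lambda$ is the maximal invariant set of $\widehat R=R\cup\bigcup_{0<i<N_0}g^iL_u$. The smallest cylinders $P_s\supset L_s$ and $Q_u\supset L_u$ have widths $\asymp\varepsilon_0$.

We consider $G$ on a box of size $O(\varepsilon_0^{1/2})$ around $L_u$. There
$$G_{1,x}=O(\varepsilon_0^{1/2}),\qquad |G_{1,xx}|\asymp|G_{2,x}|\asymp1,$$
and we may assume $G_{1,xx}<0$.

Palis and Yoccoz construct a countable class $\mathcal R$ of \emph{elements} $F=(P,Q,n)$. Here $g^n$ maps the vertical strip $P$ onto the horizontal strip $Q$, the intermediate iterates stay in $\widehat R$, and
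$$g^n(A(y,x),y)=(x,B(y,x))$$
for smooth functions $A,B$ on a product of full coordinate intervals. We call $n$ the \emph{length} of $F$, and $(y,x)$ the \emph{$F$-coordinates} of either of these two points. The \emph{widths} are $p=|P|=\max|A_x|$ and $q=|Q|=\max|B_y|$. The rectangles count as elements of length $0$. The word \emph{strip} always refers to a strip of an element.

\begin{itemize}
\item[(A1)] There are $\lambda>1$ and $u_0,v_0>0$ with $u_0v_0>1$ such that, for $n\ge1$,
$$\lambda|A_x|+u_0|A_y|\le1,\qquad\lambda|B_y|+v_0|B_x|\le1.$$
The functions $A_{yy}$, $B_{xx}$ and the first derivatives of $\log|A_x|$, $\log|B_y|$ are $O(1)$. If $P\subset P_s$, then $A_y,A_{yy}=O(\varepsilon_0)$. If $Q\subset Q_u$, then $B_x,B_{xx}=O(\varepsilon_0)$. \cite[Sect.5.3]{PY}
\end{itemize}

The \emph{simple composition} of $F$ and $F'$ is $F''=F'\circ F$. With $H=1-A'_yB_x$,
\begin{equation}\label{simple}
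A''_x=A_xA'_x/H,\qquad B''_y=B_yB'_y/H.
\end{equation}
By (A1), $H\ge1-1/(u_0v_0)$ and $H\ge\lambda\max\{|A'_x|,|B_y|\}$. Thus $p''\asymp pp'$, $q''\asymp qq'$, $p''\le p/\lambda$ and $q''\le q'/\lambda$.

Now suppose $Q\subset Q_u$ and $P'\subset P_s$. The point of $Q$ with $F$-coordinates $(y,x)$ is sent by $G$ to the point of $P'$ with $F'$-coordinates $(y',x')$ exactly when $y'=G_2(x,B(y,x))$ and
$$\Phi(x;y,x'):=G_1(x,B(y,x))-A'\bigl(G_2(x,B(y,x)),x'\bigr)=0.$$
By (A1),
\begin{equation}\label{Phi}
-\Phi_{xx}\asymp1,\qquad\Phi_y,\Phi_{xy}=O(q),\qquad\Phi_{x'},\Phi_{xx'}=O(p').
\end{equation}
Put $\delta=\delta(Q,P')=\min_{y,x'}\max_x\Phi$. When positive, this is comparable to the quantity so denoted in \cite{PY}, the distance from $Q$ to the tip of $G^{-1}P'$. At a zero of $\Phi$,
\begin{equation}\label{delta}
\Phi_x^2\asymp\max_x\Phi=\delta+O(q+p').
\end{equation}
If $\delta\gg q+p'$, the two zeros of $\Phi$ define the two \emph{parabolic compositions} $F''$, which are the branches of $F'\circ G\circ F$. Implicit differentiation and a comparison of Jacobians give
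\begin{equation}\label{parabolic}
|A''_x|=|A_xA'_x/\Phi_x|,\qquad|B''_y|=|B_yB'_y\det DG/\Phi_x|.
\end{equation}
Thus $p''\asymp pp'\delta^{-1/2}$ and $q''\asymp qq'\delta^{-1/2}$.

\subsection{The class $\mathcal R$}
A \emph{child} of $P$ is a maximal strip strictly contained in $P$. A \emph{stable curve} is the intersection of an infinite decreasing sequence of vertical strips. The set $\core(P)$ consists of the points of $P$ whose forward orbit stays in $\widehat R$ and which lie in no child of $P$. Unstable curves and $\core(Q)$ are defined by reversing time.

\begin{itemize}
\item[(A2)] $\mathcal R$ contains the transitions of the Markov partition. It is closed under simple compositions and under the parabolic compositions of certain \emph{allowed} pairs $(Q,P')$. Every element of length $>1$ arises in one of these ways from two shorter elements. Two vertical strips are disjoint or nested. A child of $P$ is the simple composition of $P$ with a transition, or a parabolic composition of $P$ with an element. \cite[Sect.5, 6]{PY}
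\item[(A3)] If $(Q,P')$ is allowed, then $\delta\ge C^{-1}(q^{1-\eta}+p'^{1-\eta})$, and every pair of smaller strips is allowed. If $\delta\ge C(q^{1-\eta}+p'^{1-\eta})$, then $(Q,P')$ is allowed. \cite[Sect.5, 6]{PY}
\item[(A4)] For $0<\rho<1$, at most $\rho^{-C\eta}$ non-simple children of $P$ have width $\ge\rho|P|$. \cite[Sect.8]{PY}
\item[(A5)] Stable curves are graphs $x=\varphi(y)$, and are $C^1$-limits of curves $A(\cdot,x)$. Two of them in the same rectangle satisfy $|\varphi'(y)-\tilde\varphi'(y)|\le C|\varphi(y)-\tilde\varphi(y)|$. In each rectangle their transverse Hausdorff dimension is $d_s$. \cite[Sect.10.5, Theorem 4]{PY}
\item[(A6)] No element has both $\core(P)\neq\emptyset$ and $\core(Q)\ne\emptyset$. Moreover $\sum_{\core(P)\ne\emptyset}|Q|^{\sigma+\kappa}<\infty$. \cite[Sect.11]{PY}
\end{itemize}
The first assertion of (A6) is the regularity of the parameter. Such an element would be bicritical for all parameter intervals containing $t$, and its widths would be arbitrarily small. The second assertion is the bound on the critical locus in \cite[Sect.11.5]{PY}.

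\subsection{Horseshoes}
Put $d_s^*=d_s^0+\kappa$ and $d_u^*=d_u^0+\kappa$.

\begin{lemma}\label{sums}
For every vertical strip $P$:
\begin{itemize}
\item[(a)] its children satisfy $|P'|\le|P|/\lambda$ and $\sum(|P'|/|P|)^\kappa\le C$;
\item[(b)] $\sum_{P'\subset P}|P'|^{d_s^*}\le C|P|^{d_s^*}$, and consequently $|d_s-d_s^0|\le\kappa$;
\item[(c)] $\sum_{P'\subset P}|P'|^d<\infty$ for every $d>d_s$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{parabolic} and (A3), a non-simple child has $|P'|\le C\varepsilon_0^{1/2}|P|$. With \eqref{simple} and (A4) this gives (a).

The sum of $(|P'|/|P|)^{d_s^*}$ over the strips reached from $P$ through simple children only is at most $C$. Indeed, $d_s^*$ exceeds by at least $\kappa/2$ the transverse dimension for the continuation of $K$. The same sum over the non-simple children of $P$ is at most $C\varepsilon_0^{d_s^0/2}$, by (a). Every $P'\subset P$ is reached by alternating these two kinds of steps, so a geometric series gives the first part of (b). It implies $d_s\le d_s^*$. Also $d_s\ge d_s^0-\kappa$, since the stable curves include those of the continuation of $K$.

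Suppose the series in (c) diverges, and let $d'<d$. For arbitrarily small $\rho$ there are at least $\rho^{-d'}$ strips with widths in $(\rho/2,\rho]$. By (a) they have bounded overlap. Pass to a subfamily and compose with words of transitions of bounded length. This gives $N\ge\rho^{-d'}/C$ elements from one rectangle to itself, with disjoint vertical strips of widths $\ge\rho/C$. They generate a horseshoe whose $N^l$ strips of generation $l$ are disjoint and have widths $\ge(\rho/C)^l$. Hence $d_s\ge\log N/\log(C/\rho)$. Letting $\rho\to0$ and $d'\to d$ gives $d_s\ge d$.
\end{proof}

\subsection{Critical points}
Let $a$ be the slope $dx/dy$ of the stable curves in $P_s$. By (A1) and (A5),
$$|a|\le C\varepsilon_0,\qquad|\Delta a|\le C(|\Delta x|+\varepsilon_0|\Delta y|).$$
Extend $a$ to the whole rectangle with the same bounds, by McShane's formula. In the same way, extend the slope $b=dy/dx$ of the unstable curves in $Q_u$. On the box around $L_u$ define
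$$\chi=G_{1,x}+bG_{1,y}-(a\circ G)(G_{2,x}+bG_{2,y}).$$
This is the determinant of the vectors $DG(1,b)$ and $(a\circ G,1)$. Reversing time changes it only by the factor $\pm\det DG$. We call the zeros of $\chi$ \emph{critical points}.

\begin{lemma}\label{crit}
\begin{itemize}
\item[(a)] $\chi$ is Lipschitz, and the critical points lie on a Lipschitz graph. If $Q\subset Q_u$ and $h\ge|Q|$, the abscissas of the points of $Q$ with $|\chi|\le h$ lie in an interval of length $Ch$.
\item[(b)] $a=A_y+O(|P|)$ on $P\subset P_s$, and $b=B_x+O(|Q|)$ on $Q\subset Q_u$. Hence $\Phi_x=\chi+O(q+p')$ at the zeros of $\Phi$.
\item[(c)] Let $\tilde Q\subset Q\subset Q_u$. The $F$-coordinates $(y,x)$ and $\tilde F$-coordinates $(\tilde y,x)$ of two points of $\tilde Q$ satisfy
$$|\Delta y|\le C|\Delta x|+C(\tilde q/q)|\Delta\tilde y|.$$
\end{itemize}
\end{lemma}

\begin{proof}
Along a horizontal segment in the box, $b$ and $a\circ G$ have Lipschitz constant $O(\varepsilon_0^{1/2})$, because $G_{1,x}=O(\varepsilon_0^{1/2})$. So $\chi_x=G_{1,xx}+O(\varepsilon_0^{1/2})$ almost everywhere on it, and
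$$|\Delta\chi|\ge|\Delta x|/C-C|\Delta y|.$$
On $Q$ we also have $|\Delta y|\le C|Q|+C\varepsilon_0|\Delta x|$. This proves (a).

By simple composition, $P$ contains a stable curve of the form $x=A(y,X(y))$ with $X'=O(1)$. Its slope is $A_y+O(|P|)$. Since $A_{xy}=O(|P|)$ and $a$ is Lipschitz, (b) follows.

For (c), differentiate $B(y,x)=\tilde B(\tilde y,x)$ and use $\tilde B_x-B_x=O(q)$, which holds by (b).
\end{proof}

\begin{lemma}\label{window}
Let $Q\subset Q_u$, $h\ge|Q|$ and $T=\{z\in Q\cap L_u\colon\chi(z)^2\le h\}$. For each $\rho>0$, at most $C(1+h/\rho)$ strips $P\subset P_s$ with $\rho/2<|P|\le\rho$ meet $G(T)$.
\end{lemma}

\begin{proof}
We may assume $h\le1$ and $T\neq\emptyset$. By Lemma \ref{crit}(a), $T$ is within $C|Q|$ of an arc $x\mapsto(x,B(y_*,x))$ of length $O(\sqrt h)$, on which $\chi=O(\sqrt h)$. By Lemma \ref{crit}(b), the image of this arc solves $dx/dy=a$ up to an error $O(\sqrt h)$. By Gronwall's inequality, $G(T)$ is within $Ch$ of an exact solution $\Gamma$.

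The curves $A(\cdot,x)$ which fill $P$ solve the same equation up to an error $O(|P|)$. So if $P$ meets $G(T)$, its section at one fixed height lies within $C(h+\rho)$ of $\Gamma$. These sections have length $\asymp\rho$, and they have bounded overlap by Lemma \ref{sums}(a).
\end{proof}

\begin{lemma}\label{fold}
Let $Q\subset Q_u$, $P'\subset P_s$ and $s\ge C(q+p')$, with $C$ large. Consider two points of $Q\cap L_u\cap G^{-1}P'$ at which $\chi$ has the same sign and $|\chi|\ge s$. In the coordinates of Sect.\ref{affine},
$$s|\Delta x|\le C(q|\Delta y|+p'|\Delta x'|),\qquad|\Delta y'|\le C(|\Delta x|+q|\Delta y|).$$
\end{lemma}

\begin{proof}
Freeze $(y,x')$ at its value for the first point. By Lemma \ref{crit}(b) and \eqref{Phi}, $\Phi_x$ has the same sign and modulus $\ge s/2$ at the two abscissas. It is monotone, so the same holds between them. The function $\Phi$ vanishes at the first abscissa and is $O(q|\Delta y|+p'|\Delta x'|)$ at the second. This gives the first inequality. The second follows from $y'=G_2(x,B(y,x))$.
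\end{proof}

\subsection{Blocks and chains}
Given $z$, call an interval of times $[i,j]$ \emph{regular} if $z_i$ lies in the vertical strip of an element of length $j-i$. For $z_n\in R$ put
$$\fin(n)=\sup\{j\colon[n,j]\text{ regular}\},\qquad\beg(n)=\inf\{i\colon[i,n]\text{ regular}\}.$$
The time $n$ is \emph{stable} if $\fin(n)=\infty$, that is, if $z_n$ is on a stable curve. It is \emph{unstable} if $\beg(n)=-\infty$.

Suppose $z\in R$ and its forward orbit stays in $\widehat R$. If $e=\fin(n)$ is finite, then $z_e\in L_u$, for otherwise we could compose with a transition. Define
$$n_0=0,\qquad e_j=\fin(n_j),\qquad n_{j+1}=e_j+N_0,$$
as long as these are finite. The element $F_j=(P_j,Q_j,e_j-n_j)$ followed during $[n_j,e_j]$ is the $j$-th \emph{block} of $z$. Note that $z_{n_j}\in\core(P_j)$. Backward blocks are defined symmetrically.

\begin{lemma}\label{union}
\begin{itemize}
\item[(a)] If $[i,j]$ and $[k,l]$ are regular and $i\le k\le j\le l$, then $[i,l]$ is regular.
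\item[(b)] If $z\in\Lambda$ and $e_{j+1}<\infty$, then $\beg(e_{j+1})\le\beg(e_j)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We use induction on $j-i$. The case $k=i$ is trivial, and $k=j$ is a simple composition. Otherwise $j-i\ge2$. By (A2), the element on $[i,j]$ is composed of shorter ones on $[i,e]$ and $[n,j]$. Here $n=e$ in the simple case, and $n=e+N_0$ in the parabolic case.

Since $z_k\in R$, we have $k\le e$ or $k\ge n$. If $k\le e$, apply the induction hypothesis to $[i,e]$ and $[k,l]$. If $k\ge n$, the induction hypothesis shows that $[n,l]$ is regular. Its vertical strip lies in that of $[n,j]$, so by (A2) and (A3) it can be composed with the element on $[i,e]$.

(b) Since $\core(P_{j+1})\neq\emptyset$, (A6) gives $\core(Q_{j+1})=\emptyset$. So $[k,e_{j+1}]$ is regular for some $k<n_{j+1}$, and then $k\le e_j$. Apply (a) to any regular $[i,e_j]$ with $i\le k$.
\end{proof}

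By (a), all $e_j$ are finite exactly when no time $n\ge0$ is stable. The points with this property form the \emph{exceptional set} $\mathcal E^+$ of \cite{PY}, and their blocks are the admissible sequences of \cite[Sect.11.7]{PY}. The backward exceptional set is denoted by $\mathcal E^-$.

\begin{itemize}
\item[(A7)] There is $\beta>1$, depending only on $g_0$, such that the blocks of any $z\in\mathcal E^+$ satisfy, for $j\ge1$,
$$P_j\subset P_s,\qquad Q_j\subset Q_u,\qquad\max\{p_{j+1},q_{j+1}\}\le q_j^\beta.$$
This is \cite[Lemma 24]{PY}, with the constant factor absorbed by a slight decrease of $\beta$.
\end{itemize}
The pair $(Q_j,P_{j+1})$ is not allowed, by the maximality of $e_j$. So (A3), \eqref{delta} and Lemma \ref{crit}(b) give
\begin{equation}\label{near}
\chi(z_{e_j})^2\le h_j:=q_j^{1-2\eta}\qquad(j\ge1).
\end{equation}

A \emph{chain} is a finite string of consecutive blocks of a point of $\mathcal E^+$ which omits its initial block. We renumber it as $(F_0,\dots,F_k)$. Then (A7) and \eqref{near} hold from $j=0$ on, and
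\begin{equation}\label{geom}
q_k^{\beta^{j-k}}\le q_j\le C\varepsilon_0,\qquad\prod_{j\le k}q_j\ge q_k^{1/\mu}.
\end{equation}

\begin{lemma}\label{count}
If $\alpha,\alpha'\ge0$ and $\alpha+\alpha'/(\sigma+\kappa)\ge1$, then $\sum p_k^\alpha q_k^{\alpha'+\kappa}<\infty$, where the sum is over all chains of all lengths.
\end{lemma}

\begin{proof}
Given $F_{j+1}$, by \eqref{near} and the time-reversed Lemma \ref{window} there are at most $C\rho^{-2\eta}$ choices of $F_j$ with $\rho/2<q_j\le\rho$. By \eqref{geom}, once $F_k$ is fixed there are thus at most $q_k^{-3\eta\beta^{j-k}}$ choices at step $j$. Also $k\le C\log\log(1/q_k)$. Hence at most $q_k^{-\kappa}$ chains end with a given $F_k$.

Finally $p^\alpha q^{\alpha'}\le p+q^{\sigma+\kappa}$ by Young's inequality. The right side is summable over the possible last blocks, by Lemma \ref{sums}(b) and (A6).
\end{proof}

\subsection{Bounded distortions}
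The distortion bounds in (A1) concern second derivatives. We need higher ones, and can afford a small loss. Let $M(F)$ be the least $M\ge1$ such that
\begin{gather*}
|D^iA|,\ |D^iB|\le M^{i-1}\quad(2\le i\le r),\\
|D^i\log|A_x||,\ |D^i\log|B_y||\le M^i\quad(1\le i<r).
\end{gather*}

\begin{lemma}\label{high}
$M(F)\le C(pq)^{-\varepsilon}$ for every $F\in\mathcal R$.
\end{lemma}

\begin{proof}
We first show that a simple or allowed parabolic composition satisfies
\begin{equation}\label{step}
M(F'')\le CM,\qquad\text{where }M=\max\{M(F),M(F')\}.
\end{equation}
Multiply all coordinates by $M$. Then $A,B,A',B',G$ have bounded derivatives of orders $1,\dots,r$, and the logarithms have bounded derivatives of orders $1,\dots,r-1$. It suffices to obtain such bounds for $F''$.

In the simple case the intermediate abscissa solves $x=A'(B(y,x),x')$. The derivative of this equation in $x$ is $H\asymp1$. Implicit differentiation and \eqref{simple} give the bounds.

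In the parabolic case put $s=\delta^{1/2}$. In the original coordinates, the derivatives of $\Phi$ of order $i\in[1,r]$ are $O(M^{i-1})$. The function $\Phi_y$ has $B_y$ as a factor, and $\Phi_{x'}=-A'_x$. So the derivatives which involve $y$ or $x'$ are $O((q+p')M^{i-1})$. Set
$$\hat\Phi(\hat x;\hat y,\hat x')=Ms^{-2}\,\Phi(s\hat x/M;\hat y/M,\hat x'/M).$$
At the zeros, $|\hat\Phi_{\hat x}|\asymp1$ by \eqref{delta}. The pure $\hat x$-derivatives of order $i\ge2$ are $O(s^{i-2})$. All other derivatives are $O((q+p')/\delta)=O(1)$, by (A3).

Therefore the solution $\hat x(\hat y,\hat x')$ has bounded derivatives of orders $1,\dots,r$. Along it, $\log|\Phi_x|=\log s+\log|\hat\Phi_{\hat x}|$ has bounded derivatives of orders $1,\dots,r-1$. Since $A''=A(y,x)$ and $B''=B'(G_2(x,B(y,x)),x')$, formula \eqref{parabolic} completes the proof of \eqref{step}.

Now put $w(F)=pq$ and $m(F)=M(F)w(F)^\varepsilon$. Call an element of positive length \emph{prime} if it is not a simple composition of shorter ones. Write $F$ as a simple composition of primes $\pi_1,\dots,\pi_l$. Composing them along a balanced binary tree, \eqref{step} gives $M(F)\le Cl^C\max_iM(\pi_i)$. On the other hand, \eqref{simple} gives $w(F)\le C\lambda^{-(l-1)}w(\pi_i)$ for each $i$. Hence
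\begin{equation}\label{primes}
m(F)\le C\max_im(\pi_i).
\end{equation}

A prime $\pi$ of length $>1$ is an allowed parabolic composition of shorter elements $F$ and $F'$. By \eqref{parabolic} and (A3),
$$w(\pi)\asymp w(F)w(F')/\delta\le C\varepsilon_0^\eta\min\{w(F),w(F')\}.$$
By \eqref{step} and \eqref{primes}, $m(\pi)$ is at most $C\varepsilon_0^{\eta\varepsilon}$ times the maximum of $m$ over shorter primes. This factor is less than $1$. So $m$ is bounded on primes by its maximum on the transitions, and \eqref{primes} finishes the proof.
\end{proof}

\subsection{Two covering lemmas}
A semialgebraic set has \emph{format} $f$ if it is a Boolean combination of at most $f$ polynomial inequalities of degree at most $f$. We use two standard facts \cite{YC}.
\begin{itemize}
\item Neighborhoods of such a set, and its images and preimages under polynomial maps, have format bounded in terms of $f$ and the degree.
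\item If $S$ has format $f$ and lies in a fixed disc of the plane, its $\xi$-neighborhood has area at most $\area(S)+C_f\xi$, for $\xi\le1$.
\end{itemize}
Say that $X$ has \emph{type} $(\alpha,n)$ if it is covered by at most $n$ semialgebraic subsets of a fixed disc, of bounded format and of total area at most $\alpha$. The next lemma will be applied a bounded number of times, so formats stay bounded.

\begin{lemma}\label{semi}
Let $\phi$ be an injective map from a rectangle $D$ to the plane. Assume that $D$ and $\phi(D)$ lie in a fixed disc, and that $|D^i\phi|\le CM^{i-1}$ for $1\le i\le r$, where $M\geq1$. Let $0<\xi<1$ and $N=M^2\xi^{-2/(r-1)}$. If $X$ has type $(\alpha,n)$, then:
\begin{itemize}
\item[(a)] $\phi(X\cap D)$ has type $\bigl(C\alpha\sup|\det D\phi|+C\xi nN,\ CnN\bigr)$;
\item[(b)] $\phi^{-1}(X)$ has type $\bigl(C(\alpha+\xi n)/\inf|\det D\phi|,\ CnN\bigr)$.
\end{itemize}
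\end{lemma}

\begin{proof}
Cut $D$ into at most $CN$ rectangles $\square$ with sides at most $\xi^{1/(r-1)}/M$. On each of them, the Taylor polynomial $\phi_\square$ of degree $r-1$ is $C\xi$-close to $\phi$ in the $C^1$ norm. Let $S$ be one of the sets covering $X$.

The set $\phi(S\cap\square)$ lies in the $C\xi$-neighborhood of $\phi_\square(S\cap\square)$. This neighborhood has area at most $\sup|\det D\phi|\cdot\area(S\cap\square)+C\xi$. Summing gives (a).

The set $\phi^{-1}(S)\cap\square$ lies in the part of $\square$ which $\phi_\square$ maps to the $C\xi$-neighborhood of $S$. These parts have disjoint interiors, and $\phi$ maps them into the $2C\xi$-neighborhood of $S$. The change of variables formula gives (b).
\end{proof}

The second lemma replaces the product inequality. Put $\gamma=(2\kappa/c)^{1/2}$, which is small. A \emph{vertical tree} of slope $L$ and exponent $d\in[2\gamma,1]$ on a bounded planar set $X$ is a countable rooted tree with the following structure. Each node $\nu$ has a weight $\ell(\nu)\in(0,1]$, and weights decrease at least by the factor $\lambda$ from parent to child. Each point of $X$ is assigned an infinite branch, and $X(\nu)$ is the set of points whose branch contains $\nu$. For some constant $C_X$:
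\begin{itemize}
\item[(T1)] $|\Delta x|\le L|\Delta y|+C_X\ell(\nu)$ on $X(\nu)$;
\item[(T2)] $\sum(\ell(\nu')/\ell(\nu))^{\gamma^2}\le C_X$, the sum being over the children $\nu'$ of $\nu$;
\item[(T3)] $\sum_\nu\ell(\nu)^d<\infty$.
\end{itemize}
A \emph{horizontal tree} is defined by exchanging $x$ and $y$.

\begin{lemma}\label{trees}
Let $X$ carry a horizontal tree of slope $L'$ and exponent $d'$, and let $LL'<1$.
\begin{itemize}
\item[(a)] If $X$ carries a vertical tree of slope $L$ and exponent $d$, then
$$\dim_HX\le\max\{d+d',\,1+4\gamma\}.$$
\item[(b)] Suppose each point of $X$ lies in infinitely many members of a countable family of sets $S$. Suppose these satisfy the vertical inequality {\rm(T1)} with weights $\ell(S)$, and $\sum\ell(S)^\theta<\infty$ for some $\theta>0$. Then
$$\dim_HX\le\max\{\theta+d'+\gamma,\,1+4\gamma\}.$$
\end{itemize}
\end{lemma}

\begin{proof}
Constants here may depend on $X$. Write $T(\nu)=-\log\ell(\nu)$, let $\hat\nu$ be the parent of $\nu$, and put $\gap(\nu)=T(\nu)-T(\hat\nu)$.

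Call $\nu$ \emph{long} if $T(\hat\nu)\le3\gamma T(\nu)$. Then $\ell(\nu)^{3\gamma}\le\ell(\hat\nu)$, so $\sum_{\rm long}\ell(\nu)^{4\gamma}<\infty$ by (T2) and (T3). By (T1), $X(\nu)$ is covered by $C/\ell(\nu)$ sets of diameter $C\ell(\nu)$. So the points with infinitely many long nodes in either tree form a set of dimension at most $1+4\gamma$. We discard them.

Say that $\nu'$ \emph{straddles} $T$ if $T(\hat\nu')<T\le T(\nu')$. Every branch has one such node for each large $T$. By (T3) and (T2), in the horizontal tree
\begin{equation}\label{straddle}
\#\{\nu'\text{ straddling }T\colon\gap(\nu')\le W\}\le Ce^{d'T+\gamma^2W}.
\end{equation}
Since $LL'<1$, a set on which the two inequalities (T1) hold with weights at most $\ell$ has diameter at most $C\ell$.

(b) Let $z\in S$ with $T=-\log\ell(S)$ large. The node $\nu'$ of $z$ which straddles $T$ is not long, so $\gap(\nu')\le T/\gamma$. By \eqref{straddle} there are at most $C\ell(S)^{-d'-\gamma}$ such nodes. Each set $S\cap X(\nu')$ has diameter at most $C\ell(S)$. These sets cover every remaining point infinitely often, and the sum of their diameters to the power $\theta+d'+\gamma$ is finite.

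(a) A pair $(\nu,\nu')$ of nodes in different trees is \emph{good} if $\nu'$ straddles $T(\nu)$ and $\gap(\nu')\le\gap(\nu)/\gamma$. Then $X(\nu)\cap X(\nu')$ has diameter at most $C\ell(\nu)$. By \eqref{straddle}, the sum of $\ell(\nu)^{d+d'}$ over good pairs with $\nu$ vertical is at most
$$C\sum_\nu\ell(\nu)^de^{\gamma\gap(\nu)}=C\sum_\nu\ell(\hat\nu)^de^{-(d-\gamma)\gap(\nu)}.$$
This is finite by (T2) and (T3), because $d-\gamma\ge\gamma^2$. The same holds with $\nu$ horizontal. So the points in infinitely many good pairs form a set of dimension at most $d+d'$.

Suppose $z$ is in only finitely many good pairs. Take a node $\nu_0$ far along one of its branches. Inductively, let $\nu_{i+1}$ be the node of the other branch which straddles $T(\nu_i)$. Then $\gap(\nu_{i+1})>\gap(\nu_i)/\gamma$ for all $i$, and so
$$T(\hat\nu_{i+1})<T(\nu_i)\le T(\nu_0)+\sum_{j=1}^i\gap(\nu_j)\le T(\nu_0)+2\gamma\gap(\nu_{i+1}).$$
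The gaps tend to infinity, so $\nu_{i+1}$ is long for all large $i$. Thus $z$ has been discarded.
\end{proof}

\section{Proof of the theorem}
We now estimate $\dim_H\Lambda$ from both sides.

\subsection{Outline}
Let $\Omega^+$ be the set of points which return deeply to the critical set infinitely often:
$$\Omega^+=\{z\in\mathcal E^+\colon|\chi(z_{e_j})|\le q_j^{1-c}\text{ for infinitely many }j\}.$$
Define $\Omega^-\subset\mathcal E^-$ by reversing time. The bad set is
$$\Lambda_*=\Lambda\cap\bigcup_{n\in\mathbb Z}g^n(\Omega^+\cup\Omega^-).$$
The lower estimate is in Sect.\ref{lower}. In Sect.\ref{good} we show that outside $\Lambda_*$ the past and the future have a product structure, to which Lemma \ref{trees} applies. In Sect.\ref{bad} we show that $\Lambda_*$ has dimension less than $d_s+d_u$. Throughout, we use that $\dim_H$ is countably stable and invariant under diffeomorphisms.

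\subsection{Lower estimate of $\dim_H\Lambda$}\label{lower}
In a given rectangle, each stable curve meets each unstable curve in one point, by (A1). This point belongs to $\Lambda$. Send it to the pair formed by the intersections of its two curves with a fixed horizontal segment and a fixed vertical segment. This map is Lipschitz by (A5) and Gronwall's inequality. Its image is the product of two sets of dimensions $d_s$ and $d_u$. Marstrand's product inequality \cite{F} gives $\dim_H\Lambda\ge d_s+d_u$.

\subsection{Upper estimate of $\dim_H(\Lambda\setminus\Lambda_*)$}\label{good}
\begin{prop}\label{P1}
$\dim_H(\Lambda\setminus\Lambda_*)\le d_s+d_u$.
\end{prop}

We first construct a tree for exceptional orbits without deep returns. Fix an element $F_0$. Let $X^+(F_0)$ be the set of points $z_{e_i}\in Q_0$, where $z\in\mathcal E^+$ and $i\ge1$, such that the $i$-th block of $z$ is $F_0$ and $|\chi(z_{e_j})|>q_j^{1-c}$ for all $j\ge i$. We renumber the blocks so that $i=0$.

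\begin{lemma}\label{future}
Let $q_0$ be sufficiently small. In $F_0$-coordinates, $X^+(F_0)$ carries a vertical tree of slope $Cq_0^c$ and exponent $d_s^*$. It also carries a family as in Lemma \ref{trees}(b), with the same slope and with $\theta=3d_s^*/(3+d_s^*)$.
\end{lemma}

\begin{proof}
\emph{The tree.} The \emph{label} $\omega_j$ of a point records the sign of $\chi(z_{e_j})$ and the dyadic number $s_j$ with $s_j\le|\chi(z_{e_j})|<2s_j$. Thus $s_j>q_j^{1-c}/2$. The root is $F_0$, with weight $1$. The other nodes of the point are the strings
$$\nu=(F_0,\omega_0,\dots,F_k,\omega_k,P),\qquad P\supset P_{k+1},\quad|P|\le h_k,$$
ordered first by the \emph{level} $k$ and then by decreasing $P$. The last node of level $k$ has $P=P_{k+1}$, by (A7). As $q_0$ is small, each such $P$ is strictly contained in $P_s$. With a large constant $C_1$, put
$$\ell(\nu)=\frac{C_1|P|}{s_k}\prod_{j<k}\frac{C_1p_{j+1}}{s_j}.$$
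The $j$-th factor is $O(q_j^{c-2\eta})$, which is small.

\emph{Proof of {\rm(T1)}.} Take two points with the node $\nu$, and let $(y_j,x_j)$ be the $F_j$-coordinates of their orbits. Lemma \ref{fold} applies at each fold, and at the last one we apply it to $(Q_k,P)$. We claim that
\begin{equation}\label{cone}
|\Delta x_j|\le C_1q_j^c|\Delta y_j|+w_j\qquad(0\le j\le k),
\end{equation}
where $w_k=C_1|P|/s_k$ and $w_j=C_1p_{j+1}w_{j+1}/s_j$.

For $j=k$ this is the first inequality of Lemma \ref{fold}. Suppose it holds for $j+1$. Then $|\Delta x_{j+1}|\le|\Delta y_{j+1}|+w_{j+1}$, and Lemma \ref{fold} gives
$$s_j|\Delta x_j|\le Cq_j|\Delta y_j|+Cp_{j+1}\bigl(|\Delta x_j|+q_j|\Delta y_j|+w_{j+1}\bigr).$$
Here $C$ does not depend on $C_1$. Since $p_{j+1}/s_j$ is small, \eqref{cone} follows for $j$. The case $j=0$ is (T1).

\emph{Proof of {\rm(T2)}.} A child of a node is obtained either by replacing $P$ with a child of $P$, or by starting a new level. Lemma \ref{sums}(a) handles the first kind.

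For the second kind fix $F_k$. Let $\mathcal W$ be the family of strips which can occur first at level $k$. By \eqref{near}, their parents meet $G(\{z\in Q_k\cap L_u\colon\chi^2\le h_k\})$, and they have widths larger than $h_k$. By Lemma \ref{window}, boundedly many parents have their width in each dyadic range. So Lemma \ref{sums}(a) gives
\begin{equation}\label{W}
\sum_{P\in\mathcal W}|P|^\kappa\le C.
\end{equation}
From $|P|\le q_k^{1-2\eta}$ we get $q_k^{1-c}\ge|P|^{1-c/2}$. The sum over labels is geometric, so
$$\sum_{\omega_k}\sum_{P\in\mathcal W}(C_1|P|/s_k)^{\gamma^2}\le C\sum_{P\in\mathcal W}|P|^{c\gamma^2/2}\le C,$$
because $c\gamma^2/2=\kappa$.

\emph{Proof of {\rm(T3)}.} Put $d=d_s^*$ and fix the string up to $F_k$. Sum over all labels and all strips $P$ of level $k$. By Lemma \ref{sums}(b) and \eqref{W},
$$\sum_{\omega_k,P}(C_1|P|/s_k)^d\le Cq_k^{-(1-c)d}h_k^{d-\kappa}\le Cq_k^{cd/2}\le\tfrac12.$$
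Hence the nodes of level $k$ contribute at most $2^{-k-1}$ to $\sum\ell(\nu)^d$.

\emph{The family.} For $k\ge1$, let $S$ be the set of points with given blocks and labels $(F_0,\omega_0,\dots,\omega_{k-1},F_k)$. These points share a node $\nu$ of level $k-1$ ending with $P_k$. By \eqref{near} and Lemma \ref{crit}(a), $|\Delta x_k|\le q_k^{1/3}$ on $S$. Starting the induction \eqref{cone} from this bound gives (T1) with $\ell(S)=\ell(\nu)q_k^{1/3}$.

Since $\theta/d_s^*+\theta/3=1$, Young's inequality gives $\ell(S)^\theta\le\ell(\nu)^{d_s^*}+q_k$. The first term is summable by (T3). By \eqref{geom}, a chain has at most $\prod_{j<k}C\log(1/q_j)\le q_k^{-\kappa}$ strings of labels. So the second term is summable by Lemma \ref{count}, applied with $\alpha=0$ and $\alpha'=1-2\kappa$.
\end{proof}

We have $\theta\le d_s^*-(d_s^0)^2/4$. By Lemma \ref{sums}(b) and the smallness of $\kappa$,
\begin{equation}\label{room}
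\max\{\theta+d_u^*+\gamma,\ 1+4\gamma\}<d_s+d_u.
\end{equation}

\begin{proof}[Proof of Proposition \ref{P1}]
By Lemma \ref{sums}, the vertical strips contained in a given one, weighted by their widths, satisfy (T2). They satisfy (T3) for every exponent larger than $d_s$. The same holds for horizontal strips and $d_u$. We call these the \emph{trees of strips}.

Let $z\in\Lambda\setminus\Lambda_*$. First suppose that $z$ has an unstable time. After replacing $z$ by an iterate, this time is $0$. If $e_0<\infty$, then $e_0$ is unstable by simple composition. By Lemma \ref{union}(b), every finite $e_j$ is then unstable. There are three cases.

\emph{Case 1: the time $0$ is stable.} Then $z$ is on a stable curve and on an unstable curve. On the set of such points in a rectangle, the two trees of strips satisfy (T1) with slopes $1/u_0$ and $1/v_0$, by (A1). Lemma \ref{trees}(a) and \eqref{room} bound its dimension by $d_s+d_u$.

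\emph{Case 2: some $n_{j+1}$ is stable.} Then $z_{e_j}\in L_u$ is on an unstable curve, and its image under $G$ is on a stable curve. The critical points with this property form a set of dimension at most $1$, by Lemma \ref{crit}(a).

At any other such point, the continuous line fields $(1,b)$ and $DG^{-1}(a,1)$ are transverse. Take affine coordinates whose axes are their directions at that point. In a small neighborhood, both fields have slope at most $1/4$ with respect to their axes. Each strip $P\subset P_s$ lies within $C|P|$ of a stable curve, and likewise for horizontal strips. So the tree of strips in $P_s$, pulled back by $G$, and the tree of strips in $Q_u$ satisfy (T1) with slope $1/4$ in a smaller neighborhood. Lemma \ref{trees}(a) applies again, and countably many neighborhoods suffice.

\emph{Case 3: $z\in\mathcal E^+$.} Since $z\notin\Omega^+$, for all large $j$ the point $z_{e_j}$ lies in $X^+(F_j)$ and on an unstable curve. Consider the set of such points in $F_j$-coordinates. By Lemma \ref{crit}(c), the tree of horizontal strips in $Q_j$ satisfies (T1) with a slope $C$ independent of $F_j$. Lemma \ref{future} provides a vertical family of slope $Cq_j^c$. For large $j$ the product of the slopes is less than $1$. By Lemma \ref{trees}(b) and \eqref{room}, the set has dimension less than $d_s+d_u$.

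Points with a stable time are treated by reversing time. One case remains.

\emph{Case 4: $z$ has neither a stable nor an unstable time.} We may assume $z\in R$, so that $z\in\mathcal E^+\cap\mathcal E^-$. The integers $\beg(e_j)$ are at most $0$, and they are non-increasing by Lemma \ref{union}(b). They tend to $-\infty$, since an eventual constant value would be a stable time.

The time $\beg(e_j)$ lies in the time interval of some backward block $F_i^-$. By Lemma \ref{union}(a) and minimality, it is the left endpoint of that interval. So a single element $\tilde F$, followed during $[\beg(e_j),e_j]$, begins with $F_i^-$ and ends with $F_j$. In particular $\tilde P\subset P_i^-$ and $\tilde Q\subset Q_j$. We may take $i$ and $j$ as large as we like. Since $z\notin\Omega^+\cup\Omega^-$, we may then assume $z_{e_j}\in X^+(F_j)$, together with the time-reversed statement for $F_i^-$.

Consider all points with given $\tilde F$, $F_i^-$, $F_j$ and these properties, in $\tilde F$-coordinates $(y,x)$. Their $F_j$-coordinates are $(y_j,x)$, and $|\Delta y_j|\le C(|\Delta x|+|\Delta y|)$ by Lemma \ref{crit}(c). As $q_j$ is small, the inequality $|\Delta x|\le Cq_j^c|\Delta y_j|+\ell$ of Lemma \ref{future} becomes
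$$|\Delta x|\le\tfrac12|\Delta y|+2\ell.$$
So we have a vertical family of slope $1/2$. Symmetrically, the time-reversed Lemma \ref{future} gives a horizontal tree of slope $1/2$ and exponent $d_u^*$. By Lemma \ref{trees}(b) and \eqref{room}, this set has dimension less than $d_s+d_u$.

We have covered $\Lambda\setminus\Lambda_*$ by countably many iterates of sets of dimension at most $d_s+d_u$.
\end{proof}

\subsection{Upper estimate of $\dim_H\Lambda_*$}\label{bad}
\begin{prop}\label{P2}
$\dim_H\Lambda_*\le d_s^0+d_u^0-c\sigma$.
\end{prop}

\begin{proof}
By symmetry it suffices to treat $\Omega^+$. For a chain $(F_0,\dots,F_k)$ with $k>m$, let $Z$ be the set of points of $P_0$ which follow
$$F_0,\ G,\ F_1,\ \dots,\ G,\ F_k$$
and arrive at a point of $Q_k\cap L_u$ with $|\chi|\le q_k^{1-c}$. If $z\in\Omega^+$, then $z_{n_1}$ belongs to infinitely many of the sets $Z$. Put $\vartheta=(1-c)\sigma$. It is enough to cover each $Z$ so that the sum of all the diameters to the power $1+\vartheta$, over all chains, is finite.

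We pull back through the last $m$ folds by polynomial approximation, and through the earlier ones by a Lipschitz bound. Put
$$\Pi=\prod_{j=k-m}^kp_jq_j,\qquad\alpha=q_k^{1-c}\prod_{j=k-m}^kp_j\prod_{j=k-m}^{k-1}q_j^{-1}.$$
By (A7), $p_{j+1}/q_j\le p_{j+1}^\mu$. Hence
\begin{equation}\label{alpha}
\Pi\le\alpha\le q_k^{1-c}\prod_{j=k-m}^kp_j^\mu.
\end{equation}

\emph{The last folds.} Let $\phi_j(y,x)=(A_j(y,x),y)$ and $\psi_j(y,x)=(x,B_j(y,x))$. These maps are injective, with Jacobians $\asymp p_j$ and $\asymp q_j$ in modulus. By Lemma \ref{crit}(a), the $F_k$-coordinates of the orbits of $Z$ lie in a rectangle of area $Cq_k^{1-c}$. The position of these orbits in $P_{k-m}$ is obtained by applying
$$\phi_k,\ G^{-1},\ \psi_{k-1}^{-1},\ \phi_{k-1},\ \dots,\ G^{-1},\ \psi_{k-m}^{-1},\ \phi_{k-m}.$$

At each of these $3m+1$ steps use Lemma \ref{semi} with $\xi=\Pi^4$. By Lemma \ref{high} we may take $M=C\Pi^{-\varepsilon}$. We choose $\varepsilon$ and $r$ so that
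$$(3m+1)\bigl(2\varepsilon+8/(r-1)\bigr)\le\kappa.$$
Then the number of semialgebraic sets never exceeds $C\Pi^{-\kappa}$. Each additive error in the area is $O(\Pi^3)$, and the later steps multiply it by $O(\Pi^{-1})$. By \eqref{alpha} the total error is $O(\alpha)$.

So the image of $Z$ in $P_{k-m}$ has type $(C\alpha,C\Pi^{-\kappa})$. Its $\alpha$-neighborhood has area at most $C\Pi^{-\kappa}\alpha$. Therefore it is covered by $C\Pi^{-\kappa}\alpha^{-1}$ sets of diameter at most $\alpha$.

\emph{The earlier folds.} The map $F_j^{-1}\circ G^{-1}$ is Lipschitz on $G(Q_j\cap L_u)$, with constant $C/q_j\le q_j^{-2}$. We choose $m$ so that $2\sum_{i>m}\beta^{-i}\le\kappa$. By \eqref{geom}, the product of these constants over $j<k-m$ is at most $q_k^{-\kappa}$. Hence $Z$ is covered by $C\Pi^{-\kappa}\alpha^{-1}$ sets of diameter at most $\alpha q_k^{-\kappa}$.

\emph{Summation.} By \eqref{alpha} and \eqref{geom}, and since $\mu\vartheta>\kappa$, the contribution of $Z$ is at most
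$$C\Pi^{-\kappa}\alpha^\vartheta q_k^{-2\kappa}\le C\,p_k^{\mu\vartheta-\kappa}\,q_k^{(1-c)\vartheta-\kappa(2+1/\mu)}.$$
By Lemma \ref{count}, the sum over all chains converges if
$$\mu\vartheta-\kappa+\frac{(1-c)\vartheta-\kappa(3+1/\mu)}{\sigma+\kappa}\ge1.$$
Recall that $\mu\sigma=4c$. For $\kappa=0$ the left side equals
$$4c(1-c)+(1-c)^2=1+2c-3c^2>1.$$
So the inequality holds for small $\kappa$. We conclude that $\dim_H\Omega^+\le1+\vartheta=d_s^0+d_u^0-c\sigma$.
\end{proof}

The number $c\sigma$ was fixed before $\kappa$, so Lemma \ref{sums}(b) gives $d_s^0+d_u^0-c\sigma<d_s+d_u$. Combining Sect.\ref{lower} with Propositions \ref{P1} and \ref{P2},
$$d_s+d_u\le\dim_H\Lambda=\max\{\dim_H(\Lambda\setminus\Lambda_*),\dim_H\Lambda_*\}\le d_s+d_u.$$
The theorem is proved. \qed

\begin{thebibliography}{99}
\bibitem{BC} M. Benedicks and L. Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. 133 (1991), 73--169.
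\bibitem{F} K. Falconer, \emph{Fractal geometry: mathematical foundations and applications}, Wiley, 1990, Chapter 7.
\bibitem{MP} C. Matheus and J. Palis, \emph{An estimate on the Hausdorff dimension of stable sets of non-uniformly hyperbolic horseshoes}, arXiv:1701.01288.
\bibitem{MPY} C. Matheus, J. Palis and J.-C. Yoccoz, \emph{Stable sets of certain non-uniformly hyperbolic horseshoes have the expected dimension}, arXiv:1712.06629.
\bibitem{MU} R. D. Mauldin and M. Urba\'nski, \emph{Dimensions and measures in infinite iterated function systems}, Proc. London Math. Soc. 73 (1996), 105--154.
\bibitem{MM} H. McCluskey and A. Manning, \emph{Hausdorff dimension for horseshoes}, Ergodic Theory Dynam. Systems 3 (1983), 251--260.
\bibitem{PT} J. Palis and F. Takens, \emph{Hyperbolicity and the creation of homoclinic orbits}, Ann. of Math. 125 (1987), 337--374.
\bibitem{PV} J. Palis and M. Viana, \emph{On the continuity of Hausdorff dimension and limit capacity for horseshoes}, Lecture Notes in Math. 1331, Springer, 1988, 150--160.
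\bibitem{PY} J. Palis and J.-C. Yoccoz, \emph{Non-uniformly hyperbolic horseshoes arising from bifurcations of Poincar\'e heteroclinic cycles}, Publ. Math. IH\'ES 110 (2009), 1--217.
\bibitem{T} H. Takahasi, \emph{Birkhoff spectrum for H\'enon-like maps at the first bifurcation}, arXiv preprint, 2015.
\bibitem{Y} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987), 285--300.
\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}

\end{document}
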